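# Holomorphic sectional curvature and rational connectedness: the integral Yau conjecture and the converse problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the degree of every quotient of the tangent sheaf of a compact Kähler manifold from below by an integral of the holomorphic sectional curvature. This proves the integral form of Yau's conjecture proposed by Fan, Wang, Yang and Yau. It also yields smooth rational projective manifolds, in every dimension at least three, with no Kähler metric of nonnegative holomorphic sectional curvature. Thus the converse of Yau's conjecture is false. Finally, we prove the Hermitian converse proposed by Yang: every rationally connected projective manifold has a uniformly RC-positive Hermitian metric.

## 1. Introduction

Throughout, $X$ is a compact connected complex manifold of dimension $n\ge1$, with holomorphic tangent bundle $T$. For a Hermitian metric on $T$ with Chern curvature $\Theta$, put
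$$R(u,\bar v,w,\bar z)=\langle\Theta(u,\bar v)w,z\rangle,\qquad H(u)=R(u,\bar u,u,\bar u)/|u|^4 .$$
The metric is *uniformly RC-positive* if at each point there is a vector $u$ such that $R(u,\bar u,v,\bar v)>0$ for all $v\ne0$.

For a Kähler metric $\omega$, let $\kappa(x)$ be the minimum of $H$ on $T_x$. More generally, let $\kappa_k(x)$ be the minimum, over $k$-dimensional subspaces $W\subset T_x$, of the mean of $H$ on the unit sphere of $W$. Averaging over subspaces gives
$$\kappa=\kappa_1\le\kappa_2\le\dots\le\kappa_n .$$

### What was known

Fan, Wang, Yang and Yau [FWYY] solve the equation
$$\Lambda_\omega(\sqrt{-1}R^h)=\mathcal P \tag{1.1}$$
for every positive tensor $\mathcal P$, provided the left side is positive for some metric. Their motivation is the RC-positivity program, which asks which curvature conditions correspond to rational connectedness. This question has two directions.

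**From curvature to rational connectedness.** Yau conjectured that a compact Kähler manifold with $H>0$ is projective and rationally connected. Heier–Wong [HW2] proved this for projective manifolds, and Yang [Y1] proved it in general. Zhang–Zhang [ZZ] treated quasi-positive $H$, and Matsumura [M] and [ZZ] obtained structure theorems for $H\ge0$. Ni–Zheng [NZ] proved projectivity when $\kappa_2>0$.

These results need a pointwise sign. Under integral hypotheses, positive total scalar curvature gives uniruledness of a projective manifold [HW1], and a positive integral of the least Ricci eigenvalue gives rational connectedness [FWYY, Corollary 5.9]. Problem 5.10(1) of [FWYY] asks whether $\int_X\kappa\,\omega^n>0$ suffices.

**From rational connectedness to curvature.** A well-known question, going back to Hitchin [H] for surfaces, asks whether rational, or even rationally connected, manifolds carry Kähler metrics with $H>0$. Such metrics exist on Hirzebruch surfaces [H] and on projectivized vector bundles over Kähler manifolds with $H>0$ [AHZ]. I recall a 2026 preprint of Shiyu Zhang constructing them on all projective toric manifolds and all rational surfaces.

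Yang [Y2] proved that a compact Kähler manifold with a uniformly RC-positive Hermitian metric is projective and rationally connected. He proposed the converse and obtained a Finsler substitute. Li–Zhang–Zhang [LZZ] proved a converse with a weaker conclusion: $T$ has positive mean curvature for some Hermitian background metric.

### New results

For a coherent sheaf $Q$, set $\deg_\omega Q=2\pi n\,c_1(Q)\cdot[\omega]^{n-1}$.

**Theorem 1 (degree inequality).** *Let $(X,\omega)$ be any compact Kähler manifold. Every torsion-free quotient $Q$ of $T$, of rank $q\geq1$, satisfies*
$$\deg_\omega Q\ \ge\ \frac{q(q+1)}2\int_X\kappa_q\,\omega^n\ \ge\ \frac{q(q+1)}2\int_X\kappa\,\omega^n .$$

**Theorem 2 (integral form of Yau's conjecture).** *Let $(X,\omega)$ be compact Kähler.*

1. *If $\int_X\kappa\,\omega^n>0$, then $X$ is projective and rationally connected.*
2. *If $n\ge2$ and $\int_X\kappa\,\omega^n=0$, then either $X$ is projective and rationally connected, or $\kappa\equiv0$ and the universal cover splits off a flat factor $\mathbb C^q$, $q\ge1$, holomorphically and isometrically.*
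3. *If $n\geq 2$ and $\int_X\kappa_2\,\omega^n>0$, then $X$ is projective. If $X$ is projective and $\int_X\kappa_k\,\omega^n>0$, then the base of its maximal rationally connected fibration has dimension less than $k$.*

**Theorem 3 (the Kähler converse fails).** *For every $n\ge3$ there is a smooth rational projective $n$-fold on which every Kähler metric satisfies $\int\kappa\,\omega^n<0$. In particular, it has no Kähler metric with $H\ge0$.*

**Theorem 4 (the Hermitian converse holds).** *A compact Kähler manifold is projective and rationally connected if and only if its tangent bundle has a smooth uniformly RC-positive Hermitian metric.*

The new implication in Theorem 4 is "only if". In Section 6 we also answer Problem 5.10(2) of [FWYY], negatively.

To my knowledge these results are new. I had no access to the literature, so attributions other than [FWYY] are from memory.

### Results used

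Besides standard Kähler and toric geometry, and Yang's implication in Theorem 4, the proofs use three facts.

* **(F1)** A compact Kähler manifold with no nonzero holomorphic $2$-form is projective (Kodaira).
* **(F2)** A projective manifold $X$ has a maximal rationally connected (MRC) fibration $X\dashrightarrow Y$, with $Y$ smooth and projective. The base is a point exactly when $X$ is rationally connected [K]. Otherwise $Y$ is not uniruled [GHS], so $K_Y$ is pseudoeffective [BDPP].
* **(F3)** A rationally connected projective manifold of dimension at least three contains a smooth rational curve $C$ with $T|_C$ ample [K, II.3 and IV.3].

## 2. Proof of the degree inequality

The Gauss–Codazzi formula for $\deg_\omega Q$ contains mixed curvature terms, whose sign is not controlled by the sign of $H$. We remove them with a divergence identity. That identity is a holomorphic form of Walczak's formula for orthogonal distributions [W]; see also Svensson [S]. The key point is that all the remaining error terms are squares.

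Let $F=\ker(T\to Q)$. Outside an analytic set $Z$ of codimension at least two, $F$ is a subbundle. On $X^\circ=X\setminus Z$, let $P$ be the orthogonal projection onto $F^\perp$, and put $\Pi=1-P$.

Use a unitary frame adapted to $T=F\oplus F^\perp$. The indices $i,j$ refer to $F$, the indices $a,b$ to $F^\perp$, and $r,s$ to all of $T$. Set
$$\beta_r=\nabla_{e_r}P,\qquad\text{so that}\qquad \beta_r^*=\nabla_{\bar e_r}P .$$
Since $F$ is holomorphic, $\beta_r^*\Pi=0$. Differentiating $P^2=P$ gives $P\beta_r^*P=0$. Hence
$$\beta_r^*=\Pi\beta_r^*P,\qquad \beta_r=P\beta_r\Pi. \tag{2.1}$$
Up to sign, $\beta$ is the second fundamental form of $F$. Define
$$V=\sum_r\beta_r^*e_r,\qquad \operatorname{div}V=\sum_s\langle\nabla_{e_s}V,e_s\rangle .$$
The $(1,0)$-vector field $V$ does not depend on the frame.

**Lemma 2.1.** *On $X^\circ$,*
$$\operatorname{div}V=\sum_{i,a}R_{i\bar ia\bar a}-|V|^2+\sum_{i,j}\langle\beta_ie_j,\beta_je_i\rangle. \tag{2.2}$$

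*Proof.* Fix $r,s$ and consider the second covariant derivatives
$$M=\nabla^2_{e_s,\bar e_r}P,\qquad M'=\nabla^2_{\bar e_r,e_s}P.$$
Differentiate the tensor identities $P\beta_r^*=0$ and $\beta_r^*\Pi=0$ along $e_s$, and $\Pi\beta_s=0$ along $\bar e_r$. This gives
$$PM=-\beta_s\beta_r^*,\qquad M\Pi=\beta_r^*\beta_s,\qquad \Pi M'=\beta_r^*\beta_s .$$
The last equation and (2.1) give $\Pi M'P=0$. The Ricci identity $M-M'=[\Theta(e_s,\bar e_r),P]$ then gives $\Pi MP=\Pi\,\Theta(e_s,\bar e_r)P$. Therefore
$$M=PM+\Pi M\Pi+\Pi MP=-\beta_s\beta_r^*+\beta_r^*\beta_s+\Pi\,\Theta(e_s,\bar e_r)P .$$

Now $\operatorname{div}V$ is the sum of $\langle Me_r,e_s\rangle$ over $r,s$. The three terms contribute, respectively,
$$-|V|^2,\qquad \sum_{i,j}\langle\beta_ie_j,\beta_je_i\rangle,\qquad \sum_{i,a}R_{i\bar aa\bar i}.$$
Finally, $R_{i\bar aa\bar i}=R_{i\bar ia\bar a}$ because the metric is Kähler. ∎

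Put $S=\sum_{a,b}R_{a\bar ab\bar b}$ and
$$\mathcal E=|V|^2+\sum_a|\beta_a|^2+\frac12\sum_{i,j}|\beta_ie_j-\beta_je_i|^2\ \ge0 .$$

**Proposition 2.2.** *The function $\mathcal E$ is integrable, and*
$$\deg_\omega Q=\int_{X^\circ}(S+\mathcal E)\,\omega^n. \tag{2.3}$$

*Proof.* Give $Q|_{X^\circ}$ the quotient metric, and let $k_Q=\Lambda_\omega(\sqrt{-1}\operatorname{tr}\Theta^Q)$. The Gauss–Codazzi equation reads
$$k_Q=S+\sum_{i,a}R_{i\bar ia\bar a}+\sum_a|\beta_a|^2+\sum_{i,j}|\beta_ie_j|^2. \tag{2.4}$$
Subtracting (2.2) gives
$$k_Q-\operatorname{div}V=S+\mathcal E. \tag{2.5}$$
It remains to justify integration near $Z$.

The quotient $Q$ defines a meromorphic section of a Grassmann bundle of $T$. Resolve it by a modification $\nu:\widetilde X\to X$. We obtain a quotient vector bundle $\widetilde Q$ of $\nu^*T$, with a smooth quotient metric, and $\nu_*c_1(\widetilde Q)=c_1(Q)$. Thus $k_Q\,\omega^n$ extends to a smooth form on $\widetilde X$, and
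$$\int_{X^\circ}k_Q\,\omega^n=\deg_\omega Q.$$
The curvature of $\omega$ is bounded, so (2.4) shows that $\beta\in L^2$. Hence $V\in L^2$ and $\mathcal E\in L^1$. By (2.2), also $\operatorname{div}V\in L^1$.

The $\varepsilon$-neighborhood of $Z$ has volume $O(\varepsilon^4)$. Cutting off the distance to $Z$ therefore gives Lipschitz functions $0\le\chi_\varepsilon\le1$, compactly supported in $X^\circ$, with $\chi_\varepsilon\to1$ on $X^\circ$ and $\|d\chi_\varepsilon\|_{L^2}\to0$. The divergence theorem gives
$$\Big|\int\chi_\varepsilon\operatorname{div}V\,\omega^n\Big|\le C\,\|d\chi_\varepsilon\|_{L^2}\|V\|_{L^2}\longrightarrow0 .$$
So $\int_{X^\circ}\operatorname{div}V\,\omega^n=0$. Integrating (2.5) proves (2.3). ∎

*Proof of Theorem 1.* Berger's averaging formula says that the mean of $H$ on the unit sphere of $F^\perp$ is $2S/(q(q+1))$. Thus $S\ge\frac{q(q+1)}2\kappa_q$, and the theorem follows from (2.3). ∎

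## 3. Proof of Theorem 2

**Lemma 3.1.** *Let $(X,\omega)$ be compact Kähler.*

*(a) If $X$ is not projective, then $T$ has a torsion-free quotient of rank at least two and nonpositive degree.*

*(b) If $X$ is projective and its MRC base has dimension $q\ge1$, then $T$ has a torsion-free quotient of rank $q$ and nonpositive degree.*

*Proof.* (a) By (F1) there is a holomorphic $2$-form $\sigma\neq0$. Let $Q$ be the image of the contraction map $T\to\Omega^1_X$. It is torsion-free of even rank $2m\ge2$. Where $Q$ is locally free, $\sigma^m$ defines a nonzero section of $(\det Q)^{-1}$. This section extends to $X$ by Hartogs' theorem, so $\deg_\omega Q\le0$.

(b) Let $f:X\dashrightarrow Y$ be the MRC fibration. Let $F\subset T$ be the saturated subsheaf generically equal to $\ker df$, and put $Q=T/F$. Outside codimension two, $df$ induces a nonzero map $\det Q\to f^*K_Y^{-1}$. Resolve $f$ by morphisms $\nu:\widetilde X\to X$ and $\tilde f:\widetilde X\to Y$. Then
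$$-c_1(Q)=\nu_*\tilde f^*c_1(K_Y)+[\text{an effective divisor}].$$
This class is pseudoeffective by (F2). Hence $\deg_\omega Q\le0$. ∎

Parts 1 and 3 of Theorem 2 follow immediately from Lemma 3.1, Theorem 1 and the monotonicity of $\kappa_k$ in $k$.

For part 2, suppose that $\int\kappa\,\omega^n=0$ and that $X$ is not a rationally connected projective manifold. Take $Q$, of rank $q$, from Lemma 3.1. Then
$$0\ge\deg_\omega Q=\int_{X^\circ}\Big(S-\frac{q(q+1)}2\kappa\Big)\omega^n+\int_{X^\circ}\mathcal E\,\omega^n .$$
Both integrands are continuous and nonnegative, so both vanish. In particular, $H(u)=\kappa(x)$ for every nonzero $u\in F_x^\perp$.

If $q=n$, then $H$ is pointwise constant. By Schur's lemma it is constant, hence zero, and $\omega$ is flat.

Suppose $q<n$. Take unit vectors $u\in F_x^\perp$ and $v\in F_x$. Average the inequality $R(w,\bar w,w,\bar w)\ge\kappa|w|^4$ over $w=u+te^{\sqrt{-1}\theta}v$, $\theta\in[0,2\pi]$. We get
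$$\kappa+4t^2R(u,\bar u,v,\bar v)+t^4H(v)\ge\kappa(1+t^2)^2 .$$
Letting $t\to0$ gives $R(u,\bar u,v,\bar v)\ge\kappa/2$. Since $\mathcal E=0$, equation (2.2) becomes
$$0=\sum_{i,a}R_{i\bar ia\bar a}+|\beta|^2\ \ge\ \frac{q(n-q)}2\kappa+|\beta|^2 .$$
Thus $\kappa\le0$. Its integral is zero, so $\kappa\equiv0$, and then $\beta=0$.

The bounded tensor $P$ is therefore parallel on $X^\circ$. The cutoffs $\chi_\varepsilon$ show that $\nabla P=0$ on $X$ in the sense of distributions, so $P$ extends to a smooth parallel projection. By de Rham's theorem, the universal cover splits off a Kähler factor tangent to its image. That factor is complete and simply connected with $H=0$, so it is $\mathbb C^q$. ∎

Theorem 1 also gives a new solvability criterion for (1.1).

**Corollary 3.2.** *If $\int_X\kappa\,\omega^n>0$, then (1.1) has a unique solution on $T$ for every $\mathcal P>0$, with the same background metric $\omega$.*

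*Proof.* Every nonzero torsion-free quotient of $T$ has positive $\omega$-degree. By [LZZ], this condition is equivalent to the existence of $h_0$ with $\Lambda_\omega(\sqrt{-1}R^{h_0})>0$. Now apply [FWYY, Corollary 1.2]. ∎

## 4. Proof of Theorem 3

We construct a rational threefold $f:X\to\mathbb P^1$ whose nonreduced fiber components have a definite share of the fiber volume in *every* Kähler class. This forces the image of $df$ to have negative degree.

### 4.1. Construction

Choose distinct $t_1,\dots,t_9\in\mathbb C$, and let $C$ be the smooth projective model of
$$y^3=\prod_{k=1}^9(t-t_k).$$
The map $t:C\to\mathbb P^1$ is branched exactly over the $t_k$. Let $\zeta$ be a primitive cube root of unity, and let $G=\mathbb Z/3$ act on $\mathbb P^2\times C$ by
$$\big([z_0:z_1:z_2],(t,y)\big)\mapsto\big([z_0:\zeta z_1:\zeta^2z_2],(t,\zeta y)\big).$$
The projective quotient $Y=(\mathbb P^2\times C)/G$ is rational, because its function field is
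$$\mathbb C\Big(t,\ \frac{z_1}{z_0y},\ \frac{z_2}{z_0y^2}\Big).$$
Indeed, these three functions are invariant, and adjoining the cube root $y$ gives the whole function field of $\mathbb P^2\times C$.

Let $p_j$, $j\in\mathbb Z/3$, be the coordinate points of $\mathbb P^2$. The action has $27$ fixed points, one for each pair $(p_j,t_k)$. At each of them the local coordinates
$$u=z_{j+1}/z_j,\qquad v=z_{j+2}/z_j,\qquad y$$
have weights $(1,2,1)$. So $Y$ is locally the toric variety of the cone $\langle e_1,e_2,e_3\rangle$ in the lattice $\mathbb Z^3+\mathbb Z\,\frac13(1,2,1)$.

Make star subdivisions, first at $a=\frac13(1,2,1)$ and then at $b=\frac13(2,1,2)$. The maximal cones become
$$\langle e_1,e_2,a\rangle,\quad\langle e_2,e_3,a\rangle,\quad\langle e_3,a,b\rangle,\quad\langle e_1,e_3,b\rangle,\quad\langle e_1,a,b\rangle. \tag{4.1}$$
Each has determinant $\pm\frac13$, and the lattice has covolume $\frac13$, so each is smooth. We also have the relations
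$$2a=b+e_2,\qquad 2b=a+e_1+e_3. \tag{4.2}$$
These subdivisions are projective modifications supported over the singular point. Performing them at all $27$ points gives a smooth rational projective threefold $X$, with a morphism $f:X\to\mathbb P^1$ induced by $t$.

### 4.2. The special fibers

Away from the $t_k$, the map $f$ is smooth with fiber $\mathbb P^2$. Fix $k$ and omit it from the notation.

Let $D$ be the strict transform of the reduced fiber $\mathbb P^2/G$. It corresponds to the ray $e_3$. Let $A_j$ and $B_j$ be the exceptional divisors over $p_j$ corresponding to $a$ and $b$. Since $t-t_k$ is a unit times $y^3$,
$$f^*(t_k)=3D+\sum_j(A_j+2B_j). \tag{4.3}$$

Let $L_j\subset D$ be the strict transform of the image of the line $\{z_{j+2}=0\}$. This line is $\{v=0\}$ near $p_j$ and $\{u=0\}$ near $p_{j+1}$. From (4.1) and (4.2) we read off the following.

* On $D$, the curves $a_j=A_j\cap D$ and $b_j=B_j\cap D$ satisfy $a_j^2=b_j^2=-2$ and $a_j\cdot b_j=1$. Curves over different points $p_j$ are disjoint.
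* The curve $L_j$ meets $a_j$ and $b_{j+1}$ transversally, once each, and meets no other exceptional curve.
* $B_j\cong\mathbb P^2$, and $b_j$ is a line in it.

Let $\Gamma$ be the class of a fiber of $f$. Let $h$ be the pullback to $X$ of the rational divisor class on $Y$ that lifts to the hyperplane class on $\mathbb P^2\times C$. Then
$$h^2\cdot\Gamma=1,\qquad h^2\cdot D=\tfrac13,\qquad h\cdot L_j=\tfrac13,\qquad h\cdot a_j=h\cdot b_j=0 .$$
The factors $\frac13$ occur because the invariant plane and the invariant lines map with degree three onto their images.

Let $Q$ be the image of $df:T\to f^*T_{\mathbb P^1}$. It is a torsion-free quotient of rank one. Along a fiber component of multiplicity $m$, the differential $df$ vanishes to order $m-1$. By (4.3),
$$c_1(Q)=2\Gamma-\sum_{k=1}^9W_k,\qquad W_k=2D_k+\sum_jB_{k,j}. \tag{4.4}$$

### 4.3. An estimate on the whole Kähler cone

**Proposition 4.1.** *Every Kähler class $\alpha$ on $X$ satisfies $c_1(Q)\cdot\alpha^2<0$.*

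*Proof.* Since $X$ is rational, $H^2(X,\mathbb R)$ is spanned by divisors. The variety $Y$ is $\mathbb Q$-factorial, and $\mathbb P^2\times C$ has Picard number two. So $H^2(X,\mathbb R)$ is spanned by $h$, $\Gamma$ and the exceptional divisors.

The coefficient of $h$ in $\alpha$ is positive, by restriction to a general fiber. After scaling,
$$\alpha=h+e\,\Gamma-\frac13\sum_{k,j}(\lambda_{k,j}A_{k,j}+\mu_{k,j}B_{k,j}),\qquad \alpha^2\cdot\Gamma=1 .$$

Fix $k$ again. The following three numbers are positive:
$$3\alpha\cdot a_j=2\lambda_j-\mu_j,\qquad 3\alpha\cdot b_j=2\mu_j-\lambda_j,\qquad 3\alpha\cdot L_j=1-\lambda_j-\mu_{j+1}.$$
The first two give $\lambda_j>0$ and $\mu_j>\lambda_j/2$. Hence $(\lambda_0,\lambda_1,\lambda_2)$ lies in the interior of the polytope
$$\Delta=\{\lambda:\ \lambda_j\ge0,\ \ \lambda_j+\tfrac12\lambda_{j+1}\le1\ \text{ for all } j\in\mathbb Z/3\}.$$
Up to cyclic permutation, the vertices of $\Delta$ are
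$$(0,0,0),\quad(1,0,0),\quad(\tfrac12,1,0),\quad(\tfrac23,\tfrac23,\tfrac23).$$
The strictly convex function $\sum\lambda_j^2$ takes the values $0,1,\frac54,\frac43$ there. Therefore
$$\sum_j\lambda_j^2<\frac43. \tag{4.5}$$

Computing on the surfaces $D$ and $B_j\cong\mathbb P^2$, we find
$$\alpha^2\cdot D=\frac13-\frac29\sum_j(\lambda_j^2-\lambda_j\mu_j+\mu_j^2),\qquad \alpha^2\cdot B_j=\frac19(2\mu_j-\lambda_j)^2 .$$
In the combination $W_k$ the $\mu_j$ cancel, and (4.5) gives
$$\alpha^2\cdot W_k=\frac23-\frac13\sum_j\lambda_j^2>\frac29 .$$
By (4.4), $c_1(Q)\cdot\alpha^2<2-9\cdot\frac29=0$. ∎

*Proof of Theorem 3.* For every Kähler metric $\omega$ on $X$, Theorem 1 and Proposition 4.1 give
$$\int_X\kappa\,\omega^3\le\deg_\omega Q<0.$$

For $n>3$, take the rational manifold $X\times\mathbb P^{n-3}$. Each of its Kähler classes is $\alpha+c\eta$, where $\alpha$ is Kähler on $X$, $c>0$, and $\eta$ is the hyperplane class. The pullback of $Q$ is a rank-one torsion-free quotient of the tangent sheaf, and
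$$c_1(Q)\cdot(\alpha+c\eta)^{n-1}=\binom{n-1}2c^{n-3}\,c_1(Q)\cdot\alpha^2<0 .$$
Theorem 1 applies again. ∎

**Remark 4.2.** Total scalar curvature does not detect these examples. With $\alpha$ normalized as above,
$$c_1(X)\cdot(\alpha+s\Gamma)^2=c_1(X)\cdot\alpha^2+6s,$$
which is positive for large $s$. For $n>3$, shrinking the factor $\mathbb P^{n-3}$ even gives Kähler metrics of positive scalar curvature.

**Remark 4.3.** On these tangent bundles, (1.1) with $\mathcal P>0$ has no solution for any Kähler background, since a solution would force every nonzero torsion-free quotient to have positive degree. So the non-Kähler backgrounds allowed in [LZZ] and [FWYY] are necessary even on rational threefolds.

## 5. Proof of Theorem 4

The "if" direction is Yang's theorem [Y2]. For the converse, let $X$ be projective and rationally connected. We make the curvature positive along one curve and then spread this positivity by a conformal change. Step 3 adapts Gauduchon's conformal method, which is also used in [FWYY, Theorem 5.8].

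For a real $(1,1)$-form $\gamma=\sqrt{-1}\gamma_{j\bar k}dz^j\wedge d\bar z^k$, write $\gamma[u]=\gamma_{j\bar k}u^j\bar u^k$.

**Step 1: one curve.** There is a smooth rational curve $C\subset X$ with $T|_C$ ample. For $n\ge3$ this is (F3), and for $n=1$ take $C=X$. For $n=2$, the surface $X$ is rational and has a birational morphism to $\mathbb P^2$ or to a Hirzebruch surface. Take a line, or a section of positive self-intersection, that avoids the blown-up points.

Write $T|_C=\bigoplus\mathcal O(d_j)$ with all $d_j>0$. Give this bundle a direct sum of positively curved metrics, and extend that metric to a smooth Hermitian metric $h$ on $T$. Define
$$\ell(u)=\text{the least eigenvalue of }\Theta^h(u,\bar u).$$
The function $\ell$ is continuous on $T$ and satisfies $\ell(cu)=|c|^2\ell(u)$. Chern curvature commutes with restriction to $C$, so $\ell$ is positive on nonzero vectors tangent to $C$.

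The curvature of $e^{-\varphi}h$ is $\Theta^h+\partial\bar\partial\varphi\otimes\mathrm{Id}$. It therefore suffices to find a smooth real function $\varphi$ such that every tangent space contains a vector $u$ with
$$\ell(u)+(\sqrt{-1}\partial\bar\partial\varphi)[u]>0. \tag{5.1}$$

**Step 2: averaging nearby curves.** The bundle $T|_C$ is globally generated and has $H^1=0$. So the space of maps $\mathbb P^1\to X$ is smooth at the inclusion of $C$, and a small ball $U$ around this point gives a holomorphic submersion
$$\Phi:\mathbb P^1\times U\to X.$$
Write $\Phi_s=\Phi(\cdot,s)$. After shrinking $U$, there is a Kähler form $\sigma$ on $\mathbb P^1$ with
$$\ell(d\Phi_s\,\xi)\ge\sigma[\xi]\qquad\text{for all } s\in U,\ \xi\in T\mathbb P^1. \tag{5.2}$$

Choose a smooth nonnegative top-degree form $\nu$ on $U$, with compact support and integral one. Regard $\sigma$ and $\nu$ as forms on the product. Integration along the fibers of $\Phi$ gives smooth forms on $X$:
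$$\Psi=\Phi_*\nu,\qquad m=\Phi_*(\sigma\wedge\nu).$$
Here $\Psi$ is a closed semipositive $(n-1,n-1)$-form, and $m$ is a top-degree form with $\int_Xm=\int_{\mathbb P^1}\sigma>0$.

**Step 3: a linear equation.** Choose a Kähler form $\omega$ so large that $\ell(u)\ge-\omega[u]$ for all $u$. Choose $\varepsilon>0$ so small that
$$c=\frac{\int_X(m-\varepsilon\omega^n)}{\int_X\omega^n}>0 .$$
The form $\Psi+\varepsilon\omega^{n-1}$ is closed and strictly positive. Hence the operator
$$\varphi\mapsto\frac{\sqrt{-1}\partial\bar\partial\varphi\wedge(\Psi+\varepsilon\omega^{n-1})}{\omega^n}$$
is elliptic and self-adjoint with respect to $\omega^n$, and its kernel consists of the constants. So there is a smooth real $\varphi$ such that $\gamma=\sqrt{-1}\partial\bar\partial\varphi$ satisfies
$$(\gamma\wedge\Psi+m)+\varepsilon(\gamma-\omega)\wedge\omega^{n-1}=c\,\omega^n. \tag{5.3}$$

Suppose that at some point $x$ no vector satisfies (5.1). Then $\gamma[u]\le-\ell(u)\le\omega[u]$ on $T_x$, so the second term of (5.3) is nonpositive at $x$.

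By (5.2), the top-degree form $(\Phi^*\gamma+\sigma)\wedge\nu$ is nonpositive at every point of $\Phi^{-1}(x)$. Integrating over that fiber shows that the first term of (5.3) is also nonpositive at $x$. This contradicts $c>0$.

Thus $e^{-\varphi}h$ is uniformly RC-positive. ∎

**Remark 5.1.** Uniformity cannot be dropped. Ordinary RC-positivity allows $u$ to depend on $v$. On a smooth surface in $\mathbb P^3$ with the induced Fubini–Study metric, the Gauss equation is
$$R(u,\bar u,v,\bar v)=|u|^2|v|^2+|\langle u,v\rangle|^2-|\mathrm{II}(u,v)|^2 .$$
For each $v$ there is $u\neq0$ with $\mathrm{II}(u,v)=0$. So even a quartic K3 surface has RC-positive tangent bundle.

## 6. Blow-ups and the second half of Problem 5.10

**Proposition 6.1.** *Let $\pi:\widetilde X\to X$ be the blow-up of a compact Kähler manifold $(X,\omega)$ along a submanifold $N$ of codimension $c\ge2$. There are Kähler metrics $\omega_\varepsilon$ on $\widetilde X$ for which the integrals of $\min H$ and $\max H$ converge to the corresponding integrals for $\omega$.*

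*Proof.* Use local coordinates $(z,w)$ with $N=\{w=0\}$. Patching the functions $|w|^2$ by a partition of unity gives a function $\rho$ near $N$. Locally it has the form $\sum\rho_{j\bar k}(z,w)w_j\bar w_k$, with a smooth positive definite matrix $(\rho_{j\bar k})$.

Choose a smooth function $\phi$ on $(0,\infty)$ with $\phi(t)=\log t$ for $t\le\frac12$ and $\phi(t)=0$ for $t\ge1$. Off the exceptional divisor, set
$$\omega_\varepsilon=\pi^*\omega+\delta\varepsilon^2\sqrt{-1}\partial\bar\partial\,\phi(\rho/\varepsilon^2).$$
This form extends smoothly to $\widetilde X$, and it equals $\pi^*\omega$ outside $\{\rho\le\varepsilon^2\}$.

Dilate coordinates centered at $p\in N$ by $1/\varepsilon$. Then $\varepsilon^{-2}\omega_\varepsilon$ converges smoothly on compact subsets of $\mathbb C^{n-c}\times\mathrm{Bl}_0\mathbb C^c$, uniformly in $p$, to
$$\pi^*\omega(p)+\delta\sqrt{-1}\partial\bar\partial\,\phi(\rho_p(w)),\qquad \rho_p(w)=\sum\rho_{j\bar k}(p)w_j\bar w_k.$$
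Where $\rho_p\le\frac12$, this limit is the restriction of a Kähler form on $\mathbb C^n\times\mathbb P^{c-1}$. Elsewhere it is positive for a fixed small $\delta>0$, independent of $p$.

Hence $\omega_\varepsilon$ is Kähler for small $\varepsilon$. On $\{\rho\le\varepsilon^2\}$ its curvature is $O(\varepsilon^{-2})$ and its volume is $O(\varepsilon^{2c})$. This region contributes $O(\varepsilon^{2c-2})$ to either integral, which tends to zero. ∎

Problem 5.10(2) of [FWYY] asks whether $\int\max H\,\omega^n<0$ (respectively $\le0$) implies that $K_X$ is ample (respectively nef). Both answers are no. A product of two curves of genus at least two has a metric with $H<0$. By Proposition 6.1, its blow-up at a point has a Kähler metric with $\int\max H\,\omega^2<0$, although its canonical bundle is not nef.

Proposition 6.1 also shows that every iterated smooth blow-up of $\mathbb P^n$ has a Kähler metric with $\int\kappa\,\omega^n>0$. By Theorem 3, the existence of such a metric is nevertheless not a birational invariant when $n\ge3$. Yau's question whether *pointwise* positivity of $H$ survives blow-ups is not settled here.
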